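\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcounter{para}[section]
\newcommand{\para}{\medskip\stepcounter{para}\noindent\textbf{\thesection.\thepara}\ \ }

\title{Mixing Hamiltonian diffeomorphisms\\ of four-manifolds with rational symplectic class}
\author{Claude}
\date{Autonomous unpublished manuscript}

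\begin{document}
\maketitle

\begin{abstract}
Katok proved in 1979 that every closed surface carries a smooth mixing Hamiltonian diffeomorphism. We study the same existence problem in dimension four. We prove that a closed connected symplectic four-manifold with rational symplectic class, for instance any complex projective surface, carries Hamiltonian diffeomorphisms with the Kolmogorov property, arbitrarily $C^\infty$-close to the identity. These maps are ergodic and mixing for the Liouville measure and have positive metric entropy. The same holds for toric four-manifolds, and for the four-ball with maps infinitely tangent to the identity at the boundary.

We first show that, up to a null set, every ellipsoid is symplectomorphic to a star-shaped domain whose Reeb flow is a suspension of a Katok map. This gives an autonomous system with non-uniformly hyperbolic energy levels. We then destroy the energy integral by synchronized couplings placed on two homoclinic orbits. The Kolmogorov property comes from a version of Hopf's argument in which measurable functions are restricted to an invariant cylinder of zero measure.
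\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\para Let $(M,\omega)$ be a closed connected symplectic manifold and $\mu$ its Liouville measure. \emph{Is there a $C^\infty$ Hamiltonian diffeomorphism of $M$ which is ergodic, or even mixing, for $\mu$?} Autonomous Hamiltonians are excluded by the conservation of energy. KAM theory provides open sets of non-ergodic maps, which accumulate on the identity.

This paper gives a positive answer in dimension four, whenever $[\omega]$ is proportional to a rational class. No symmetry or product structure of $M$ is required.

\para If only a volume form has to be preserved, the question has long been settled. After the ergodic examples of Anosov and Katok \cite{AK}, Katok \cite{K79} constructed Bernoulli diffeomorphisms of all surfaces. His maps come from the disc and are flat at its boundary, so on oriented surfaces they are Hamiltonian. Brin, Feldman and Katok \cite{BFK} treated all dimensions, and Dolgopyat and Pesin \cite{DP} obtained non-zero Lyapunov exponents. These extensions rest on two facts: a manifold with a volume form is a ball up to a null set, and volume-preserving skew products abound. Neither has a symplectic counterpart.

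In symplectic dimension four, one can take products of surface examples. The conjugation method gives ergodic maps in the presence of a Hamiltonian torus action; see Katok \cite{K73}, and Le Roux and Seyfaddini \cite{LRS} for all toric manifolds. Those maps have zero entropy and are not mixing. For more general manifolds, Polterovich \cite{Po} constructed strictly ergodic Hamiltonian \emph{loops}, which define skew products on $\T\times M$. Transitivity is generic in the $C^1$ topology \cite{ABC}, but a $C^1$-generic symplectomorphism with positive metric entropy has to be partially hyperbolic \cite{ACW}. Berger and Turaev \cite{BT} obtained positive metric entropy $C^\infty$-close to the identity of the disc. We know of no earlier smooth mixing Hamiltonian diffeomorphism of $\C P^2$, nor of an ergodic one on a K3 surface.

\para Our main tool comes from the study of Arnold diffusion. It is the coupling lemma, an idea of Herman developed by Marco and Sauzin \cite{MS02,MS04}, which Lazzarini, Marco and Sauzin \cite{LMS} used to construct wandering domains of controlled size. A product system is composed with the time-one map of a Hamiltonian $U\otimes g$. The function $g$ equals $1$ near one point of a chosen orbit of the second factor, and vanishes near the other points of that orbit. Above this orbit, the first factor then receives exactly the kick generated by $U$.

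In \cite{LMS} the chosen orbit is that of a periodic polydisc. Here it is homoclinic to a hyperbolic periodic orbit, and $U$ is supported in domains which are wandering for the motion above it. The coupling thus prescribes the scattering map \cite{DLS} of an invariant cylinder. Scattering maps have been used to obtain transitivity \cite{NP}, and recently ergodicity \cite{Pa}, on normally hyperbolic laminations of zero volume. We use them to control the Liouville measure of the whole manifold.

\para The construction has three parts.

We first need an autonomous system whose energy levels are hyperbolic and fill $M$. Suspending a Katok map $K$ gives a star-shaped domain of $\R^4$ with hyperbolic Reeb flow; this way of producing Reeb flows from disc maps is that of \cite{ABHS}. The difficulty, which is where symplectic rigidity enters, is to embed this domain with \emph{full} volume. We cut a toric domain along a hypersurface and then displace the cut. The two sides of the cut contribute $K$ and a conjugate of $K^{-1}$ to the return map, and a symmetry of $K$ makes the product equal to $K^2$. Two ideas here are borrowed: filling a manifold from a symplectic curve is due to Biran \cite{Bi} and Opshtein \cite{O07,O13}, and the relevance of commutators to full fillings was pointed out by Edtmair \cite{Ed}.

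Next, we add couplings which make the energy drift. They decay at the boundary fast enough to preserve a system of cones, as in the pointwise partially hyperbolic constructions of \cite{DP,HPT}.

Finally we prove the Kolmogorov property. The map is not partially hyperbolic and we have no information on its central Lyapunov exponents, so neither the theorem of Burns and Wilkinson \cite{BW} nor Pesin's ergodic decomposition is available. We show instead that a function which is constant on stable and unstable arcs has a well-defined trace on the invariant cylinder. The couplings force this trace to be constant.

\para The paper is organized as follows. Section~\ref{s:res} contains the statements. The star-shaped domains are defined in Section~\ref{s:katok} and embedded in Section~\ref{s:fill}. The diffeomorphism is constructed in Section~\ref{s:coupling}, and its ergodic properties are established in Section~\ref{s:hopf}. The distortion estimates are in the appendix.

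\section{Presentation of the results}\label{s:res}

\subsection{Kolmogorov maps on ellipsoids and closed manifolds---Theorem~\ref{t:A}}

Let $\T=\R/\Z$. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$, and $\Phi^H$ is the time-one map. An \emph{ellipsoid} is an open set
\[
E(a,b)=\{(z,w)\in\C^2:\ \pi|z|^2/a+\pi|w|^2/b<1\}.
\]
For a symplectic manifold $V$ and $c>0$, we write $cV$ for $V$ with its form multiplied by $c$. We say that $V$ \emph{fills} $V'$ if there is a symplectic embedding $V\to V'$ whose image has full measure. This relation is transitive.

An automorphism of a finite measure space is \emph{Kolmogorov} if all its non-trivial factors have positive entropy. It is then mixing of all orders \cite{Ro}.

\begin{thm}\label{t:A}
Let $M$ be a closed symplectic four-manifold and let $E\subset M$ be an open set symplectomorphic to an ellipsoid. Every neighbourhood of $0$ in $C^\infty(M)$ contains functions $H,P$, vanishing to infinite order outside $E$, such that $\Phi^H\circ\Phi^P$ restricts to a Kolmogorov automorphism of $(E,\mu)$.
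\end{thm}

Taking for $E$ a round ball in a large torus, we get Kolmogorov Hamiltonian diffeomorphisms of the closed four-ball which are infinitely tangent to the identity along the boundary.

\begin{cor}
Let $(M,\omega)$ be a closed connected symplectic four-manifold. Assume that $[\omega]$ is proportional to a rational class, or that $M$ is toric. Then the identity is a $C^\infty$ limit of Hamiltonian diffeomorphisms which are Kolmogorov for $\mu$.
\end{cor}

\begin{proof}
It suffices that an ellipsoid fills $M$. In the rational case this is a theorem of Opshtein \cite{O07,O13}: up to a null set, $M$ is a standard disc bundle over a Donaldson curve, and the part of this bundle over an open disc is an ellipsoid. A toric manifold is filled by the interior of a convex toric domain with polygonal moment image. Sufficiently thin ellipsoids embed in such a domain with arbitrarily small loss of volume \cite{CHMP}, and therefore the open ellipsoid of the same volume embeds in its interior \cite{CG}.
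\end{proof}

\subsection{Katok domains---Theorems~\ref{t:B} and~\ref{t:C}}

In Section~\ref{s:katok} we define, for every large integer $A$, a star-shaped domain $\Omega_A\subset\C^2$ with smooth boundary. Theorem~\ref{t:A} is the combination of the next two statements.

\begin{thm}[Filling]\label{t:B}
Every ellipsoid is filled by $c\,\Omega_A$, for some $c>0$ and some $A$.
\end{thm}

\begin{thm}[Dynamics]\label{t:C}
The conclusion of Theorem~\ref{t:A} holds for every open set $E\subset M$ symplectomorphic to some $c\,\Omega_A$.
\end{thm}

\subsection{Further comments}

We do not treat arbitrary irrational classes $[\omega]$. Edtmair \cite{Ed} has shown that any closed connected symplectic four-manifold contains an ellipsoid whose complement has arbitrarily small volume. With Theorem~\ref{t:A}, this gives a Kolmogorov component of almost full measure. To get full measure we would need the supremum of these volumes to be attained by an open ellipsoid, and we have not proved this.

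We also do not know whether our maps are Bernoulli, nor how fast they mix.

\section{A star-shaped domain carrying a Katok map}\label{s:katok}

Let $D\subset\C$ be the open disc of area $1$. On $\bar D$ we use
\[
I=\pi|z|^2,\qquad \phi=\arg z/2\pi,\qquad \rho=1-I.
\]

\subsection{The slowed-down suspension}

We recall the construction of \cite{K79}, in the form of a flow. The symmetric matrix $L=\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$ acts on $\T^2$ and fixes the four half-periods. Let $e^{\pm\ell}$, $\ell>0$, be its eigenvalues, and let $x_0,y_0$ be orthonormal coordinates along its expanding and contracting directions. On $\T^2\times\R$, with last coordinate $\sigma$, put $S(m,\sigma)=(Lm,\sigma-\ell)$. Near the line through each half-period, centre $x_0,y_0$ at that half-period and set
\[
x=e^\sigma x_0,\qquad y=e^{-\sigma}y_0,\qquad q=x^2+y^2.
\]
These functions are $S$-invariant.

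The point $m_0=(\frac14,0)$ is fixed by $L^2$. Let $W_0$ be the segment of its stable line with centre $m_0$ and half-length $2$. Fix $q_0>0$ so small that the four sets $\{q<2q_0\}$ are embedded, disjoint, and disjoint from $W_0\times[0,\infty)$. We call the sets $\{q<q_0\}$ the \emph{tubes}.

Choose a concave non-decreasing function $\psi$, smooth on $(0,\infty)$, with $\psi(q)=q\log^2q$ near $0$ and $\psi(q)=1$ for $q\ge q_0$. Then
\begin{equation}\label{e:psi}
0\le q\psi'\le\psi,\qquad q^2|\psi''|\le C\psi,\qquad \psi\le C\sqrt q.
\end{equation}
In the tubes we define
\[
X=\pa_\sigma+\psi(q)(x\pa_x-y\pa_y),\qquad \vt^x=dx-\psi x\,d\sigma,\qquad \vt^y=dy+\psi y\,d\sigma .
\]
Outside the tubes these objects extend as the vertical vector field and the forms $e^\sigma dx_0$, $e^{-\sigma}dy_0$, and we put $\psi=1$, $\psi'=0$. Let $(e_x,e_y,X)$ be the frame dual to $(\vt^x,\vt^y,d\sigma)$.

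Remove the four lines and let $\cN$ be the quotient by $S^2$ and by $m\mapsto-m$. The field $X$ descends to $\cN$. So do the pairs $(\vt^x,\vt^y)$ and $(e_x,e_y)$, up to a common sign which will play no role. The orbit of $m_0$ gives a hyperbolic closed orbit $\gamma$.

Since $X$ is $S$-invariant, its flow from $\sigma=0$ to $\sigma=\ell$, followed by $S$, defines a map $K$ of the four-punctured sphere. It preserves the finite area form $dx_0\wedge dy_0/\psi$, and $K^2$ is the return map of $X$ in $\cN$.

\begin{lemma}\label{l:K}
After normalizing the area, the punctured sphere can be identified symplectically with $D$ minus three points, in such a way that:
\begin{enumerate}
\item $K$ extends to the time-one map of a time-dependent Hamiltonian on $\bar D$ which vanishes to infinite order on $\pa D$;
\item $-K(-z)=K^{-1}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a puncture, $K$ is the time-$\ell$ map of the Hamiltonian $xy$. The area of $\{x^2+y^2<q\}$ is proportional to $1/\log(1/q)$. We take this area and the angle $2\arg(x+iy)$ as symplectic polar coordinates. In them, $xy=\frac q2\sin(2\arg(x+iy))$ is smooth and flat at the puncture. We fill in three punctures, and replace the one at $0\in\T^2$ by a boundary circle.

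The quarter turn of $\T^2$, combined with $\sigma\mapsto-\sigma$, reverses $X$. It induces an area-preserving involution of the closed disc which conjugates $K$ to $K^{-1}$. By the equivariant Moser theorem, we may take this involution to be $z\mapsto-z$.

Finally, $K$ is the composition of the time-one map of a cut-off of the flat boundary Hamiltonian with a compactly supported area-preserving map of $D$. The latter is Hamiltonian.
\end{proof}

\subsection{The domains $\Omega_A$}

Fix a smooth function $k$ on $\T\times\bar D$, flat along $\T\times\pa D$ and supported where $|\theta|<\frac1{10}$ or $|\theta-\frac12|<\frac1{10}$, as follows. On the first interval, $-k(\theta,\cdot)$ generates $K$. On the second, $k$ is determined by
\begin{equation}\label{e:sym}
k(\tfrac12-\theta,z)=-k(\theta,-z).
\end{equation}
By Lemma~\ref{l:K}, $-k$ also generates $K$ on the second interval. For a positive integer $A$, set
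\[
\Omega_A=\{(z,w)\in D\times\C:\ \pi|w|^2<A\rho+k(\theta,\hat z)\},\qquad \theta=\frac{\arg w}{2\pi},\quad \hat z=e^{-2\pi iA\theta}z.
\]
We take $A$ large; in particular $|k|\le A\rho/20$.

\begin{prop}\label{p:dom}
For $A$ large, $\Omega_A=\{G<1\}$, where $G$ is homogeneous of degree two, smooth and positive off the origin. Let $\alpha$ be the restriction to $\pa\Omega_A$ of the radial Liouville form. Outside four closed orbits, its Reeb flow is smoothly conjugate to the flow of $R=X/u$ on $\cN$, where $u\ge1$ is a bounded smooth function. Near each removed line, $u$ depends only on $(x,y)$, and
\begin{equation}\label{e:u}
|\nabla u|\le C,\qquad \psi\,|\nabla^2u|\le C .
\end{equation}
The form $\alpha\wedge d\alpha$ corresponds to a constant multiple of $u\,\psi^{-1}d\sigma\wedge\vt^x\wedge\vt^y$.
\end{prop}

\begin{proof}
Since $k$ is flat at $\rho=0$, the boundary is smooth, and infinitely tangent to $\pa E(1,A)$ along the circle $w=0$. Off this circle it is parametrized by $(\theta,\hat z)\in\T\times D$. With $\hat\phi=\phi-A\theta$,
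\[
\alpha=I\,d\hat\phi+(A+k)\,d\theta .
\]
This is a contact form as soon as $A+k-I\pa_Ik>0$. So for $A$ large the boundary is transverse to the radial field, and $\Omega_A$ is star-shaped.

The Reeb orbits, parametrized by $\theta$, are the trajectories of $-k$. The return map to $\theta=-\frac14$ is therefore $K^2$. The return time is $A+T_0$, where $T_0$ does not depend on $A$ and $dT_0=(K^2)^*\lambda-\lambda$, with $\lambda=I\,d\hat\phi$.

Near a puncture let $X_0=\psi(x\pa_x-y\pa_y)$. Cartan's formula shows that $T_0$ is the integral, along the orbit segment of $X_0$ of duration $2\ell$, of
\[
u_0=\lambda(X_0)+c_1xy+c_2,
\]
with constants $c_1,c_2$. We extend these local functions to a smooth function $u_0$ on $\cN$ whose integral between consecutive returns is $T_0$, and we put $u=u_0+A/2\ell$. The two flows are then special flows with the same base and the same roof.

For $j=1,2$, the $j$-th derivatives of the smooth coordinates of $\bar D$ with respect to $(x,y)$ are $O(q^{-j/2})$. Hence those of $u_0$ are $O(\psi q^{-j/2})$, and \eqref{e:u} follows from \eqref{e:psi}. The last assertion holds because both forms are invariant and have proportional fluxes through the section.
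\end{proof}

\subsection{Crossing the stable manifold}

Write a tangent vector, modulo $X$, as $j(e_x+pe_y)$. When it is transported by the flow of $X$, the variational equation gives
\begin{equation}\label{e:var}
\begin{aligned}
dj/d\sigma&=\kappa j, &\qquad \kappa&=\psi+2\psi'(x^2+xyp),\\
dp/d\sigma&=Q, & Q&=-2\psi p-2\psi'(x+yp)(y+xp).
\end{aligned}
\end{equation}
At $p=\pm1$ we have $\pm Q<0$, so the condition $|p|\le1$ is strictly preserved in forward time. Since $2(x^2-|xy|)\ge(1-\sqrt2)q$, \eqref{e:psi} gives
\begin{equation}\label{e:kappa}
\kappa\ge\psi/2\qquad\text{for }|p|\le1 .
\end{equation}
Exchanging $x$ and $y$ and reversing time leaves all these formulas unchanged. We shall use this symmetry without further comment.

\begin{lemma}\label{l:cross}
Every Lipschitz arc in $\cN$ along which $\vt^x=1$ and $|\vt^y|\le1$ meets the stable manifold $W^s(\gamma)$. The intersections are topologically transverse.
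\end{lemma}

\begin{proof}
By \eqref{e:var} and its symmetric version, the tangent plane of $W^s(\gamma)$ satisfies $|\vt^x|<|\vt^y|$ modulo $X$. So a local defining function of $W^s(\gamma)$ is strictly monotone along the arc. This proves the second claim.

Push a short subarc forward along the flow to the section $\sigma=0$, iterate it by $K^2$, and lift it to $\R^2$. We obtain graphs of $1$-Lipschitz functions of $x_0$. Along every forward orbit in $\cN$ we have $\int\psi\,d\sigma=\infty$. Indeed $|d\log q/d\sigma|\le2\psi$ in the tubes, so a finite integral would keep $\psi$ bounded below. By \eqref{e:kappa} and monotone convergence, the widths of our graphs tend to infinity.

The midpoint of a graph of width $2$ is within distance $1$ of a lift of $m_0$, so this graph meets a lift of $W_0$. By the choice of $q_0$, $W_0\subset W^s(\gamma)$.
\end{proof}

\section{Displacing a wall---proof of Theorem~\ref{t:B}}\label{s:fill}

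\subsection{Overview}

For a surface $\Sigma$ with a $1$-form $\beta$ such that $d\beta$ is an area form, let
\[
\cD(\Sigma,\beta)=\big(D\times\Sigma,\ dI\wedge d\phi+d(\rho\beta)\big).
\]
If $\chi:\Sigma\to\Sigma'$ satisfies $\chi^*\beta'=\beta+df$, then
\begin{equation}\label{e:gauge}
(z,m)\mapsto\big(e^{2\pi if(m)}z,\ \chi(m)\big)
\end{equation}
is a symplectic map $\cD(\Sigma,\beta)\to\cD(\Sigma',\beta')$. On $\C$, put $s=\pi|m|^2$ and $\theta=\arg m/2\pi$. The substitution $w=\sqrt{A\rho}\,m$ identifies $\cD(\C,As\,d\theta)$ with $D\times\C$, and the part over $\Delta=\{s<1\}$ with $E(1,A)$.

Our intermediate model lies over an annulus with coordinates $(\xi,\eta)$:
\[
\cT_{A,c}=\cD\big(\T\times(-\tfrac12,\tfrac12),\ (A\eta+c)\,d\xi\big),\qquad c\in\R.
\]

\begin{prop}\label{p:wall}
For every large integer $A$ there is $c$ such that $\Omega_A$ fills $\cT_{A,c}$.
\end{prop}

\begin{prop}\label{p:curve}
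For every integer $N\ge2$ and every $c\in\R$, $\frac12\cT_{4N,c}$ fills $E(1,N)$.
\end{prop}

By a theorem of Buse and Hind \cite{BH}, combined with McDuff's result on open ellipsoids \cite{Mc}, any given ellipsoid is filled by a multiple of $E(1,N)$ for all sufficiently large $N$. Theorem~\ref{t:B} thus follows from these two propositions.

\subsection{Proof of Proposition~\ref{p:wall}}

Put $\theta'=\theta-\frac12$ and consider the two regions of $\C$
\[
O_1=\{|\theta|<\tfrac1{10},\ |s-1|<\tfrac1{10}\},\qquad O_2=\{|\theta'|<\tfrac1{10},\ |s-1|<\tfrac1{10}\}.
\]
Choose an area-preserving embedding $\chi$ of $\Delta\cup O_1\cup O_2$ into $\R\times(-\frac12,\frac12)$ which maps $\Delta$ onto the square $(-\frac12,\frac12)^2$ and is given by
\[
(\xi,\eta)=(s-\tfrac12,-\theta)\ \text{ on }O_1,\qquad (\xi,\eta)=(\tfrac12-s,\theta')\ \text{ on }O_2 .
\]
It exists by Moser's argument in its non-compact form \cite{GS}. We have $\chi^*((A\eta+c)d\xi)=As\,d\theta+df$, where
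\[
f=-As\theta+c\xi+c_1\ \text{ on }O_1,\qquad f=-As\theta'+c\xi+c_2\ \text{ on }O_2,
\]
and the constants $c_1,c_2$ do not depend on $c$. Composing \eqref{e:gauge} with reduction of $\xi$ modulo $1$ gives a symplectic immersion
\[
\Psi:\cD(\Delta\cup O_1\cup O_2,\ As\,d\theta)\to\cT_{A,c}.
\]
It is injective away from $O_1\cup O_2$, its image has full measure, and it glues the part over $O_1$ to the part over $O_2$. A point $(s,\theta,I,\phi)$ over $O_1$ is glued to the point $(s',\theta',I,\phi')$ over $O_2$ given by
\[
s'=2-s,\qquad \theta'=-\theta,\qquad \phi-As\theta+c+c_1=\phi'-As'\theta'+c_2 .
\]
Since $(s'-1)\theta'=(s-1)\theta$, the last relation says that
\[
\hat\phi'=\hat\phi+c+c_1-c_2-A/2 .
\]
We choose $c$ so that $\hat\phi'=\hat\phi+\frac12$, that is, $\hat z'=-\hat z$.

In these coordinates $\Omega_A$ is the set where the function
\[
A\rho\,(s-1)-k(\theta,\hat z)
\]
is negative. It lies over $\Delta\cup O_1\cup O_2$ and coincides with $\{s<1\}$ away from $O_1\cup O_2$. By \eqref{e:sym}, the gluing changes the sign of this function. So outside its zero set, exactly one point of each glued pair belongs to $\Omega_A$. Hence $\Psi$ embeds $\Omega_A$ with full measure. \qed

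\subsection{Proof of Proposition~\ref{p:curve}}

The \emph{standard disc bundle of weight $a$} over a closed symplectic surface $(\Sigma,\omega_\Sigma)$ is the bundle $\{I<1\}$ in a Hermitian line bundle with a connection form $\Theta$ such that $a\,d\Theta=-\omega_\Sigma$. Its symplectic form is $d(-a\rho\Theta)$, and the Liouville field of this primitive is $\rho\,\pa_\rho$. Its volume is $\frac a2\int\omega_\Sigma$. Over a proper open subset of $\Sigma$ it has the form $a\cD(\cdot,\beta)$. We follow the method of \cite{Bi,O13}.

\medskip\noindent\emph{A curve of positive genus.} Let $V$ be the standard bundle of weight $1$ over the round sphere of area $N$. It is an open subset of the holomorphic bundle $\mathcal O(N)$, and its form tames the complex structure near the zero section. If $V_\infty$ is the fibre over $\infty$, then $V\setminus V_\infty=E(1,N)$.

Let $\zeta$ be the affine coordinate on the sphere and $Z$ the holomorphic fibre coordinate. For small $\delta>0$, the curve
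\[
\Sigma=\{Z^2=\delta(\zeta^{2N}-1)\}
\]
is a closed connected symplectic surface in $V$. It has genus $N-1$, area $2N$ and self-intersection $4N$. It meets $V_\infty$ at two points, where it is horizontal, hence symplectically orthogonal to $V_\infty$.

Let $V'$ be a standard bundle of weight $\frac12$ over $\Sigma$. The symplectic neighbourhood theorem identifies a neighbourhood of $\Sigma$ in $V$ with one in $V'$, in such a way that $V_\infty$ becomes two fibres.

\medskip\noindent\emph{A Liouville form.} The form
\[
\lambda'=-\rho\Theta-\frac1{4\pi}\,d\arg\big(1-\delta(\zeta^{2N}-1)/Z^2\big)
\]
is a smooth primitive of $\omega$ on $V\setminus\Sigma$, since the singularities of its two terms along $Z=0$ cancel. We modify it three times by exact forms.

First, far from the zero section the argument is single-valued. Cutting it off, we get $\lambda'=-\rho\Theta$ outside a compact set.

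Second, near $\Sigma$, the difference between $\lambda'$ and the Liouville form of $V'$ is closed. It has zero period on meridians, because both forms have residue $-\frac12$. After adding a closed form on $\Sigma$ to the connection of $V'$, the difference is exact. So we can make the two forms agree near $\Sigma$.

Third, the Liouville field of $\lambda'$ is now tangent to $V_\infty$ near $\Sigma$ and outside a compact set. We make it tangent everywhere by adding the differential of a compactly supported function which vanishes on $V_\infty$ and whose normal derivative cancels $\lambda'$ on the symplectic normal bundle of $V_\infty$.

The backward Liouville flow of $\lambda'$ is complete on $V\setminus\Sigma$, because it moves away from $\Sigma$ and is standard outside a compact set. We use the Liouville flows of $V'$ and $V$ to extend the identification near $\Sigma$ to a symplectic immersion $V'\to V$. It is injective, since an image point determines the time at which, and the direction along which, its forward trajectory reaches $\Sigma$. Both manifolds have volume $N/2$, so $V'$ fills $V$.

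As $V_\infty$ is invariant, its preimage consists of the two fibres. Hence, with $\Sigma^\circ=\Sigma\setminus V_\infty$, the manifold $\frac12\cD(\Sigma^\circ,\beta)$ fills $E(1,N)$, for some $\beta$ with $\int d\beta=4N$.

\medskip\noindent\emph{The annulus.} Take a non-separating simple closed curve in $\Sigma^\circ$. Removing a suitable graph from $\Sigma^\circ$ leaves an open annulus of full area with this curve as its core. We parametrize it by a map $\chi$ from $\T\times(-\frac12,\frac12)$, with $\chi^*d\beta=4N\,d\eta\wedge d\xi$. Then $\chi^*\beta=(4N\eta+c')d\xi+df$ for some constant $c'$.

Compose $\chi$ with a compactly supported area-preserving shear along a closed curve which crosses the core once. This changes $c'$ by the flux of the shear, which can be any real number. So we may assume $c'=c$, and \eqref{e:gauge} concludes the proof. \qed

\section{Cones and synchronized couplings}\label{s:coupling}

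We begin the proof of Theorem~\ref{t:C}. Rescaling $\omega$, we assume $E=\Omega_A$. By Proposition~\ref{p:dom}, $E$ contains the open set of full measure
\[
Y=\cN\times(0,1),\qquad \omega=d(r\alpha),\qquad r=G.
\]

\subsection{The autonomous system}

We identify $\gamma$ with $\R/T\Z$ by means of the Reeb flow, and put
\[
\Lambda=\gamma\times(0,1).
\]
Let $h=\sum\eps_jh_j$, where each $h_j$ is a smooth non-decreasing function on $[0,1]$, constant near $0$ and zero near $1$, and where $\sum\eps_jh_j'>0$ on $(0,1)$. If the $\eps_j>0$ decrease fast enough, then $H=h(G)$, extended by zero, is smooth on $M$, flat outside $E$, and as $C^\infty$-small as we wish. We may assume that $\tau=h'\le\frac14$. Multiplying $h$ by a constant outside a countable set, we may also assume that
\begin{equation}\label{e:irr}
\tau(r)/T\ \text{ is irrational for almost every }r .
\end{equation}
On $Y$, the map $F_0=\Phi^H$ is the time-one map of $\tau(r)R$. On $\Lambda$ it is $(t,r)\mapsto(t+\tau(r),r)$.

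\subsection{Cones}

Let $a_0(r)>0$ be a continuous function with $a_0\le\min(r,1-r)$ and $|\tau'|a_0\le\tau$. Let $b_0$ be the constant fixed in the appendix. The \emph{unstable cone} $\cC^u$ consists of the multiples of the vectors
\begin{equation}\label{e:cone}
e=e_x+p\,e_y+a\,\pa_r+\frac b\psi\,R,\qquad |p|\le1,\quad |a|\le a_0(r),\quad |b|\le b_0 .
\end{equation}
The \emph{stable cone} $\cC^s$ is obtained by exchanging $x$ and $y$. Curves tangent to $\cC^u$ are parametrized so that $\vt^x=1$. On compact subsets of $Y$, this parameter is comparable to arc length.

\begin{prop}\label{p:cones}
Let $(P_j)$ be a locally finite family of smooth functions with disjoint compact supports in $Y$. If the numbers $\eps_j$ are small enough, then $F=F_0\circ\Phi^{\sum\eps_jP_j}$ has the following properties, as well as the symmetric ones for $F^{-1}$, $\cC^s$ and $\vt^y$.
\begin{enumerate}
\item $DF(\cC^u)\subset\cC^u$, and $|\vt^x(DFv)|\ge\nu\,|\vt^x(v)|$ for $v\in\cC^u$, where $\nu>1$ is a continuous function on $Y$.
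\item Let $e_n$ be the push-forward of $e_x$ by $F^n$, normalized by $\vt^x(e_n)=1$. On each compact subset of $Y$, the divergence of $e_n$ and the $C^2$ norms of its integral curves are bounded independently of $n\ge0$.
\end{enumerate}
\end{prop}

The proof is in the appendix.

Let $\cN_0$ be the compact complement of the tubes in $\cN$. Fix $t_0>0$ so small that all Lipschitz curves $c:[-t_0,t_0]\to\cN$ with $c(0)\in\cN_0$ and
\[
\dot c=\pm\big(e_x+pe_y+(b/\psi)R\big),\qquad |p|\le1,\quad |b|\le b_0,
\]
stay in a compact set. These curves form a compact family for uniform convergence. By Lemma~\ref{l:cross} there is a compact, forward invariant piece $W\subset W^s(\gamma)$ such that
\begin{equation}\label{e:W}
\text{each of these curves meets }W .
\end{equation}

\subsection{The couplings}\label{ss:kick}

By Lemma~\ref{l:cross}, homoclinic points are dense in the local strong unstable curve of the point $0\in\gamma$. A compact subarc of this curve meets $W$ in a finite set. We can therefore choose on it two homoclinic points $n_1,n_2\notin W$, on distinct orbits $o_1,o_2$ and outside the closures of the tubes.

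Parametrize $o_i$ by Reeb time, with $o_i(0)=n_i$. Then $o_i(t)$ is asymptotic to $t\in\gamma$ in the past, and to $t+t_i\in\gamma$ in the future, for some constant $t_i$. We use $(t,r)$ as coordinates on
\[
\Gamma_i=o_i\times(0,1)\simeq\R\times(0,1),
\]
and we write $T_i(t,r)=(t+t_i,r)$.

Around $n_i$ take a flow box $\cB_i$ with coordinates $(t,p_1,p_2)$, $|t|<t_*$, in which $\alpha=dt+\frac12(p_1dp_2-p_2dp_1)$ and $o_i\cap\cB_i=\{p_1=p_2=0\}$. We take the boxes so small that their closures are disjoint from each other, from the tubes, from $W$, from $\gamma$ and from the other homoclinic orbit. With $\varpi=\sqrt r\,(p_1,p_2)$, the symplectic form above $\cB_i$ is the product form $dr\wedge dt+d\varpi_1\wedge d\varpi_2$.

Choose a locally finite cover of $(0,1)$ by relatively compact open intervals $J_j$. Choose short open intervals $J'_j$, and closed rectangles $\mathcal R_j$ containing the closure of $\mathcal Q_j=J'_j\times J_j$ in their interior. We require the $\mathcal R_j$ to be disjoint, with locally finite projections to $(0,1)$, and contained in
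\[
\{(t,r):\ 0<t<\min(t_*,\tau(r)/2)\}.
\]
In particular, the interior of each $\mathcal R_j$ is a wandering domain for $F_0$ on $\Gamma_i$.

Let $U_{1j},U_{2j}$ be smooth functions supported in $\mathcal R_j$ and equal to $t$ and $r$, respectively, on $\mathcal Q_j$. Let $g_j(\varpi)$ equal $1$ near $0$, with support so small that $U_{ij}\otimes g_j$ has compact support in $\cB_i\times(0,1)$. We define
\begin{equation}\label{e:F}
P=\sum_{i,j}\eps_{ij}\,U_{ij}\otimes g_j,\qquad F=\Phi^H\circ\Phi^P .
\end{equation}
The $\eps_{ij}>0$ are chosen so small that Proposition~\ref{p:cones} applies, and that the series converges in $C^\infty(M)$ to a function in the prescribed neighbourhood of $0$.

We impose one more condition. The flow of $U_{ij}$ has at most countably many eigenvalues on $L^2(\mathcal R_j)$. By the spectral theorem, after excluding countably many values of $\eps_{ij}$,
\begin{equation}\label{e:spec}
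\text{every $\Phi^{\eps_{ij}U_{ij}}$-invariant function in $L^2(\mathcal R_j)$ is invariant under the flow of }U_{ij}.
\end{equation}

The next statement is the form which the coupling lemma of \cite{MS02,MS04,LMS} takes here. Put $U_i=\sum_j\eps_{ij}U_{ij}$.

\begin{lemma}\label{l:coupling}
The surfaces $\Lambda$ and $\Gamma_i$ are $F$-invariant, and $F=F_0$ near $\Lambda$. If $m=(t,r)\in\Gamma_i$ and $0<t<\tau(r)$, then
\[
F^{-n}(m)=F_0^{-n}(m),\qquad F^n(m)=F_0^n\big(\Phi^{U_i}(m)\big),\qquad n\ge1 .
\]
\end{lemma}

\begin{proof}
The synchronization conditions $g_j=1$, $dg_j=0$ hold at $\varpi=0$. Hence the Hamiltonian field of $P$ is tangent to $\Gamma_i$ and equals that of $U_i$ there. The support of $U_i$ lies in the fundamental domain $\{0<t<\tau(r)\}$ of $F_0$. So the orbit of $m$ can meet it only at time $0$.
\end{proof}

\section{Hopf's argument on a cylinder---proof of Theorem~\ref{t:C}}\label{s:hopf}

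\subsection{Overview}

An \emph{unstable arc} is a compact $C^1$ arc all of whose backward iterates under $F$ are tangent to $\cC^u$. Stable arcs are defined symmetrically. We do not need these arcs to form foliations.

Let $\cH$ be the set of bounded measurable functions $f$ on $Y$ for which there is a set $Y_f$ of full measure with the following property: $f(m)=f(m')$ whenever $m,m'\in Y_f$ are joined by a finite chain of stable arcs, or by a finite chain of unstable arcs. If $f\in\cH$, then $f\circ F^n\in\cH$ for all $n\in\Z$.

We first reduce Theorem~\ref{t:C} to showing that $\cH$ contains only constants. We then define the trace of $f\in\cH$ on $\Lambda$, prove that it is constant, and propagate this to $Y$.

\begin{lemma}\label{l:pinsker}
If every element of $\cH$ is constant almost everywhere, then $F$ is Kolmogorov on $Y$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the finite partition generated by finitely many relatively compact coordinate balls of $Y$, and $\pa\mathcal P$ the union of their boundaries. Almost every $m\in Y$ has two properties. By the Borel--Cantelli lemma, $\operatorname{dist}(F^nm,\pa\mathcal P)\ge n^{-2}$ for large $n$. By Birkhoff's theorem, the forward orbit of $m$ visits some compact subset of $Y$ with positive frequency.

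Let $c$ be a chain of stable arcs from such a point $m$ to a point $m'$, and let $l_n=\int_{F^nc}|\vt^y|$. By Proposition~\ref{p:cones}, $l_n$ is non-increasing. At each visit to the compact set we have $l_{n+1}\le l_n-\epsilon\min(l_n,1)$, with a fixed $\epsilon>0$. So $l_n$ decays exponentially.

If $F^nc$ meets $\pa\mathcal P$ and $n$ is large, then $\operatorname{dist}(F^nm,\pa\mathcal P)\le Cl_n$, which is impossible. Hence $F^nm$ and $F^nm'$ lie in the same atom for all large $n$. The indicator of any set in the future tail $\sigma$-algebra of $\mathcal P$ is thus constant along stable chains, on a set of full measure. The same holds for the past tail and unstable chains.

Both tails coincide modulo null sets with the Pinsker algebra of the factor generated by $\mathcal P$ \cite{Ro}. By assumption this algebra is trivial, so the factor is Kolmogorov. An increasing sequence of such factors generates the Borel $\sigma$-algebra, and an increasing limit of Kolmogorov factors is Kolmogorov \cite{Ro}.
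\end{proof}

\subsection{Measures on arcs}

Integral curves of the fields $e_n$ of Proposition~\ref{p:cones} are relatively compact in the $C^1$ topology, as long as they stay in a compact set. Their limits as $n\to\infty$ are unstable arcs. Moreover, the local flows of the $e_n$ have Jacobians bounded above and below, uniformly in $n$. Pushing measures to the space of curves and taking weak limits, we obtain the following two facts, for unstable arcs and likewise for stable arcs.

\begin{itemize}
\item[(M1)] Let $O$ be a small open set such that the curves $[-t_1,t_1]\to Y$ tangent to the cone and centred in $O$ stay in a compact set. There is a measure on arcs $c:[-t_1,t_1]\to Y$ for which $c(0)$ has distribution $\mu|_O$, and each $c(t)$ has distribution at most $C\mu$.

\item[(M2)] Let $\Sigma$ be a small piece of smooth hypersurface transverse to all non-zero vectors of the cone, with a smooth measure $dm$. There are a neighbourhood $O$ of the centre of $\Sigma$ and a measure $\mathfrak m$ on short arcs for which $c(0)$ has distribution $dm$, and such that the image of $\mathfrak m\otimes dt$ by $(c,t)\mapsto c(t)$ is at most $C\mu$, and at least $C^{-1}\mu$ on $O$.
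\end{itemize}

For (M2), note that the flow boxes of the $e_n$ over $\Sigma$ are injective and cover a fixed neighbourhood of its centre, by uniform transversality.

\subsection{Traces}

Write $\Gamma_\delta$ for the $\delta$-neighbourhood of a set $\Gamma$. Let $\Gamma\subset Y$ be an embedded surface. A bounded measurable function $\tilde f$ on $\Gamma$ is the \emph{trace} of $f$ if each point of $\Gamma$ has a neighbourhood $O$ with the following property: for every $\epsilon>0$ there is a continuous function $g$ on $O$ such that
\[
\int_{\Gamma\cap O}|\tilde f-g|<\epsilon,\qquad \limsup_{\delta\to0}\ \delta^{-2}\int_{O\cap\Gamma_\delta}|f-g|\,d\mu<\epsilon .
\]
This notion is invariant under diffeomorphisms. The trace is unique almost everywhere if it exists: for continuous $g,g'$, the quantity $\delta^{-2}\int_{O\cap\Gamma_\delta}|g-g'|\,d\mu$ is asymptotically bounded below by a fixed multiple of $\int_{\Gamma\cap O}|g-g'|$.

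Near $\gamma$ we have coordinates $(x,y,\sigma)$, centred on $\gamma$, in which $X=\pa_\sigma+x\pa_x-y\pa_y$. Fix a neighbourhood $\cB=\{|x|,|y|<\epsilon_0\}$ whose closure misses the tubes and the boxes $\cB_i$. Let $\Sigma^u\subset\{y=0\}$ be the product with $(0,1)$ of a small local unstable manifold of $\gamma$, made of strong unstable arcs of the Reeb flow centred on $\gamma$. Let $\pi^u:\Sigma^u\to\Lambda$ be the smooth projection along these arcs. We define $\Sigma^s$ and $\pi^s$ in the same way.

\begin{prop}\label{p:trace}
Every $f\in\cH$ has a trace $f_\Lambda$ on $\Lambda$. Moreover:
\begin{enumerate}
\item if $\Gamma\subset\Sigma^u$ is the product of a Reeb orbit segment with $(0,1)$, then $f$ has trace $f_\Lambda\circ\pi^u$ on $\Gamma$, and similarly for $\Sigma^s$ and $\pi^s$;
\item there is a neighbourhood $O_\Lambda$ of $\Lambda$, independent of $f$, such that if $f_\Lambda$ is a constant then $f$ equals this constant almost everywhere on $O_\Lambda$.
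\end{enumerate}
\end{prop}

\begin{proof}
Write $\Sigma=\Sigma^u$. We work near a point of $\Sigma$, and the constants $C$ are local.

\medskip\noindent\emph{Step 1: restriction to $\Sigma$.} The hypersurface $\Sigma$ is transverse to $\cC^s$, so (M2) applies to stable arcs. For $\mathfrak m\otimes dt$-almost every $(c,t)$ we have $c(t)\in Y_f$. Two arcs with the same centre form a chain, so $f(c(t))$ depends only on $c(0)$. This defines a measurable function $f_\Sigma$ almost everywhere on $\Sigma$, independently of the local choices.

Let $g$ be continuous and $O'\subset O\cap\Sigma_\delta$ measurable. If $c(t)\in O'$, then $|t|\le C\delta$. So the lower bound in (M2) gives
\begin{equation}\label{e:star}
\int_{O'}|f-g|\,d\mu\le C\delta\int_{\Sigma\cap O'_{C\delta}}\big(|f_\Sigma-g|+o(1)\big)\,dm,
\end{equation}
where $o(1)$ tends to zero with $\delta$, by uniform continuity of $g$.

\medskip\noindent\emph{Step 2: unstable arcs near $\Sigma$.} The backward Reeb orbit of a point near $\Sigma$ stays in $\cB$ during a $\sigma$-time $\log(\epsilon_0/|y|)$. There $F=F_0$ and $dp/d\sigma=-2p$. The tangent \eqref{e:cone} of an unstable arc at this point therefore has $|p|\le Cy^2$. Since $dy=\vt^y-y\,d\sigma$, we get $|\dot y|\le C|y|$ along unstable arcs. In particular, short unstable arcs centred in $\Sigma_\delta$ stay in $\Sigma_{C\delta}$.

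On $\Sigma$ itself the whole backward orbit stays in $\cB$, and $r$ is constant along it. Under backward iteration, the coefficients $p$ and $a$, and the difference of the coefficients $b$ of two vectors with $p=a=0$, grow exponentially unless they vanish. So only one direction remains in $\cC^u$ for all negative times, namely the strong unstable one. The unstable arcs in $\Sigma$ are thus the orbits of a smooth local flow $\mathsf h_t$ along the fibres of $\pi^u$.

\medskip\noindent\emph{Step 3: $f_\Sigma$ is constant along these fibres.} Apply (M1) to unstable arcs centred in a small set $O_1\Subset O$, and fix a small $t$. For almost every arc, $f(c(t))=f(c(0))$. By Step 2 and \eqref{e:star}, for continuous $g$,
\[
\frac1\delta\int_{\{c(0)\in\Sigma_\delta\}}|g(c(t))-g(c(0))|\ \le\ \frac C\delta\int_{O\cap\Sigma_{C\delta}}|f-g|\,d\mu\ \le\ C\|f_\Sigma-g\|_{L^1}+o(1),
\]
where the $L^1$ norm is taken on a fixed relatively compact piece of $\Sigma$. As $\delta\to0$, the arcs involved approach orbits of $\mathsf h_t$ uniformly, by compactness and Step 2. Hence
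\[
\int_{O_1\cap\Sigma}|g\circ\mathsf h_t-g|\,dm\le C\|f_\Sigma-g\|_{L^1}.
\]
Letting $g\to f_\Sigma$ in $L^1$, we get $f_\Sigma\circ\mathsf h_t=f_\Sigma$. So $f_\Sigma=f^u\circ\pi^u$ for some function $f^u$ on $\Lambda$.

\medskip\noindent\emph{Step 4: conclusion.} Let $\Gamma$ be as in (1); it may be a piece of $\Lambda$. Take $g_0$ continuous on $\Lambda$ and close to $f^u$ in $L^1$, and let $g$ be a continuous extension of $g_0\circ\pi^u$. The surface $\Gamma$ is transverse to the fibres of $\pi^u$ in $\Sigma$. So \eqref{e:star}, with $O'=O\cap\Gamma_\delta$, gives
\[
\limsup_{\delta\to0}\ \delta^{-2}\int_{O\cap\Gamma_\delta}|f-g|\,d\mu\le C\|f^u-g_0\|_{L^1}.
\]
Thus $f$ has trace $f^u\circ\pi^u$ on $\Gamma$. Symmetrically, we obtain a function $f^s$ for $\Sigma^s$. Both $f^u$ and $f^s$ are the trace of $f$ on $\Lambda$, so they coincide. This proves (1).

If $f_\Lambda$ is constant, so is $f_\Sigma$, and (2) follows from the lower bound in (M2).
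\end{proof}

By invariance of traces under diffeomorphisms,
\begin{equation}\label{e:equiv}
(f\circ F^n)_\Lambda=f_\Lambda\circ F_0^n,\qquad n\in\Z .
\end{equation}

\subsection{The trace on $\Lambda$ is constant}

Let $f\in\cH$. We view $f_\Lambda$ as a function on $\R\times(0,1)$ which is $T$-periodic in $t$. We compute in two ways the trace of $f$ on $\Gamma_i$, near a point $m=(t,r)$ with $0<t<\tau(r)$.

For large $n$, the map $F^{-n}$ sends a neighbourhood of $m$ in $\Gamma_i$ into $\Sigma^u$. There, Proposition~\ref{p:trace} gives the trace of $f\circ F^n$. By \eqref{e:equiv} and Lemma~\ref{l:coupling}, the trace of $f$ at $m$ is
\[
f_\Lambda\big(F_0^n\,\pi^u F^{-n}m\big)=f_\Lambda(m).
\]
Using $\Sigma^s$ instead, the same trace is
\[
f_\Lambda\big(F_0^{-n}\pi^sF^nm\big)=f_\Lambda\big(T_i\,\Phi^{U_i}m\big).
\]
By uniqueness,
\begin{equation}\label{e:scat}
f_\Lambda=f_\Lambda\circ T_i\circ\Phi^{U_i}\qquad\text{almost everywhere on }\{0<t<\tau(r)\}.
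\end{equation}

On $\{\tau/2<t<\tau\}$ the map $\Phi^{U_i}$ is the identity, so $f_\Lambda=f_\Lambda\circ T_i$ there. This applies to every $f\circ F^n$, and $T_i$ commutes with $F_0$. By \eqref{e:irr}, the $F_0$-iterates of this strip cover almost all of $\Lambda$. Hence $f_\Lambda=f_\Lambda\circ T_i$ almost everywhere, and \eqref{e:scat} becomes
\[
f_\Lambda\circ\Phi^{U_i}=f_\Lambda .
\]
By \eqref{e:spec}, $f_\Lambda$ is invariant under the flows of $U_{1j}$ and $U_{2j}$. On $\mathcal Q_j$ these flows are the translations in $r$ and in $t$. So $f_\Lambda$ is almost everywhere equal to a constant $c_j$ on $\mathcal Q_j$.

Applied to $f\circ F^n$, this shows that $f_\Lambda$ is almost everywhere constant on each $F_0^n(\mathcal Q_j)$. If $r\in J_j$ and $\tau(r)/T$ is irrational, these open sets cover the circle $\gamma\times\{r\}$. The circle is connected, so $f_\Lambda=c_j$ almost everywhere near it. Thus $f_\Lambda=c_j$ almost everywhere on $\gamma\times J_j$. Since the $J_j$ cover $(0,1)$, the trace $f_\Lambda$ is a constant $c_f$.

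\subsection{Conclusion of the proof}

By \eqref{e:equiv}, all the functions $f\circ F^n$ have the same constant trace $c_f$. By Proposition~\ref{p:trace}, $f=c_f$ almost everywhere on the open set
\[
O_*=\bigcup_{n\in\Z}F^n(O_\Lambda).
\]
The piece $W$ is forward invariant and misses the boxes $\cB_i$. So the forward $F$-orbits of points of $W\times(0,1)$ are $F_0$-orbits and converge to $\Lambda$. Hence $W\times(0,1)\subset O_*$.

Apply (M1), with $t_1=t_0$, to unstable arcs centred in the interior of $\cN_0\times(0,1)$. These arcs stay in compact sets locally uniformly, by the choice of $t_0$ and because $a_0\le\min(r,1-r)$. By \eqref{e:W}, each of them passes through $O_*$, during a time interval of positive length. For almost every arc, $f(c(t))=f(c(0))$ for almost every $t$, and $f(c(t))=c_f$ for almost every $t$ such that $c(t)\in O_*$. Therefore $f=c_f$ almost everywhere on $\cN_0\times(0,1)$. The same holds for each $f\circ F^n$.

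It remains to see that every orbit of $F$ meets $\cN_0\times(0,1)$. An orbit which stays above the tubes is an $F_0$-orbit. Since $\tau\le\frac14$ and $u\ge1$, the function $q$ changes by a factor less than $2$ during one step. The corresponding orbit of $X$ would thus stay in $\{q<2q_0\}$ for all positive and negative times. This is impossible, since it runs along a hyperbola or a half-axis.

So $f=c_f$ almost everywhere on $Y$. By Lemma~\ref{l:pinsker}, $F$ is Kolmogorov on $Y$, which has full measure in $E$. Theorem~\ref{t:C} is proved, and with it Theorem~\ref{t:A}. \qed

\appendix
\section{Proof of Proposition~\ref{p:cones}}

We transport a vector field $j\,e$, with $e$ as in \eqref{e:cone}, by the flow of $\tau R=vX$, where $v=\tau/u$. A dot denotes the derivative along trajectories.

\subsection{First-order estimates}

The variational equation consists of \eqref{e:var} and two equations for the remaining components:
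\begin{equation}\label{e:first}
\dot j=v\kappa j,\qquad \dot p=vQ,\qquad \dot a=-v\kappa a,\qquad \dot b=v(-\kappa^*b+\psi\Xi).
\end{equation}
Here
\[
\kappa^*=\kappa-\frac{X\psi}\psi=\psi+2\psi'(y^2+xyp),\qquad \Xi=u\,\frac{\tau'}\tau\,a-e_xu-p\,e_yu .
\]
As in \eqref{e:kappa}, $\kappa^*\ge\psi/2$ for $|p|\le1$. By \eqref{e:u} and the choice of $a_0$, on the cone we have $|\Xi|\le\Xi_0$, with a constant $\Xi_0$ independent of $r$ and $b$. We fix $b_0=3\,\Xi_0$.

On each face of the box $\{|p|\le1,\ |a|\le a_0,\ |b|\le b_0\}$, the system \eqref{e:first} points strictly inwards. Also $|j|$ is strictly increasing.

\subsection{Second-order estimates}

Assume that $e$ lies in the cone. Let $p_1,a_1,b_1$ be the derivatives of $p,a,b$ along $e$, and let $d=\operatorname{div}_\mu e$. Below, the constants in $O(\cdot)$ are continuous functions of $r$.

The field $je$ is transported by the flow, which preserves $\mu$. So, for any function $\chi$ of time and position,
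\[
(e\chi)^{\textstyle\cdot}=e(\dot\chi)-v\kappa\,e\chi,\qquad\text{and}\qquad \dot d=-v\kappa\,d-e(v\kappa).
\]
Near the removed lines, the functions $\log v$, $\kappa$, $\kappa^*$, $Q$ and $\psi\Xi$ do not depend on $\sigma$. For fixed $(p,a)$, they have bounded gradients in $(x,y)$, by \eqref{e:psi} and \eqref{e:u}. The $(x,y)$-component of $e$ is bounded, because that of $R/\psi$ is $(x,-y)/u$. So their derivatives along $e$, for fixed $(p,a)$, are $O(1)$ on all of $Y$.

The partial derivatives of $\kappa$, $\kappa^*$ and $\psi\Xi$ with respect to $p$ and $a$ are $O(\psi)$, and
\[
\pa_pQ=-2\psi-2\psi'(x^2+y^2+2xyp)\le0 .
\]
Differentiating \eqref{e:first}, we obtain
\begin{align*}
\dot p_1&=v\big((\pa_pQ-\kappa)\,p_1+O(1)\big),\\
\dot a_1&=v\big(-2\kappa\,a_1+O(1+\psi|p_1|)\big),\\
\dot b_1&=v\big(-(\kappa+\kappa^*)\,b_1+O(1+\psi|p_1|+\psi|a_1|)\big),\\
\dot d&=v\big(-\kappa\,d+O(1+\psi|p_1|)\big).
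\end{align*}
Put $(\zeta_1,\zeta_2,\zeta_3,\zeta_4)=\psi\cdot(p_1,a_1,b_1,d)$. Each damping coefficient above is at least $\kappa$, and multiplication by $\psi$ lowers it by $\kappa-\kappa^*$. Since $\kappa^*\ge\psi/2$,
\[
|\zeta_i|^{\textstyle\cdot}\le v\psi\Big(-\tfrac12|\zeta_i|+C(r)\big(1+\textstyle\sum_{i'<i}|\zeta_{i'}|\big)\Big).
\]
This system is triangular and $r$ is a first integral. We can therefore choose successively continuous functions $Z_1(r),\dots,Z_4(r)$ such that the inequalities $|\zeta_i|\le Z_i(r)$ are strictly preserved.

The field $e_x$ has $p=a=b=0$. By Proposition~\ref{p:dom}, its divergence is $e_x\log(u/\psi)$, and the product of this function with $\psi$ is bounded. Taking $Z_4$ large, we may assume that $e_x$ satisfies all these inequalities.

\subsection{Perturbation}

Let $\mathcal J$ be the set of data $(p,a,b,\zeta_1,\dots,\zeta_4)$, over points of $Y$, which satisfy the inequalities of the last two subsections. It is closed, and compact over compact subsets of $Y$. A volume-preserving diffeomorphism acts on such data through its $2$-jet, and this action is continuous.

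We have shown that $F_0$ maps $\mathcal J$ into its interior and strictly expands $|\vt^x|$. On the compact support of $P_j$, these strict inequalities persist for $F_0\circ\Phi^{\eps_jP_j}$ if $\eps_j$ is small. Outside the supports, $F$ has the same $2$-jet as $F_0$. So $F(\mathcal J)\subset\mathcal J$, and assertion (1) holds.

By induction, the data of every $e_n$ lie in $\mathcal J$, which gives assertion (2). The statements for $F^{-1}$ follow by symmetry. \qed

\end{document}
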